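\documentclass[10pt]{article}
\usepackage{a4,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ex}{Example}[section]
\newenvironment{example}{\begin{ex}\rm}{\hfill $\Diamond$ \end{ex}\vskip4pt}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\aaa}{\mathfrak{a}}

\begin{document}

\begin{center}
{\bf \Large Lie algebras of vector fields without two-point invariants,
their infinite transitivity and application to flexible varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
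{\bf Abstract}
\end{center}
\begin{quotation}
A Lie algebra of analytic or algebraic vector fields can be prolonged to any number $m$ of points.
We show that if the prolongation to two points has full rank at every pair of distinct points,
then either the algebra is finite-dimensional or all its prolongations have full rank everywhere.
It follows that a doubly transitive group of automorphisms of an affine variety,
generated by connected algebraic subgroups,
is either infinitely transitive or a group of affine transformations of a vector space.
As the main application we prove the conjecture of Arzhantsev, Kuyumzhiyan and Zaidenberg
that on a generically flexible affine variety finitely many one-parameter unipotent subgroups
generate a group which is infinitely transitive on its open orbit.
Two subgroups always suffice, and one of them can be prescribed.
We also show that an analytic driftless control system with complete vector fields
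which can steer any four points simultaneously can steer any finite number of them.
\end{quotation}

\section{Introduction and formulation of the problem}
\label{Introduction}

Our starting point is a pair of articles \cite{AFKKZ, AKZ} on automorphisms of affine varieties.
Their setting is an irreducible affine variety $X$ of dimension $n\geq 2$
over an algebraically closed field $\kk$ of characteristic zero.
A nonzero locally nilpotent derivation (LND) $\delta$ of $\kk[X]$ is a vector field on $X$ whose flow
\begin{equation}
U=\{\exp(t\delta):\ t\in\kk\}\subset\Aut(X)
\end{equation}
is a one-parameter unipotent group, or {\it $\Ga$-subgroup}.
All such subgroups together generate a group $\SAut(X)$.
The variety is {\it generically flexible} if $\SAut(X)$ has an open orbit $O$.
An action is {\it $m$-transitive} if it is transitive on ordered $m$-tuples of distinct points,
and {\it infinitely transitive} if this holds for all $m$.

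The following results were obtained there:
\begin{enumerate}
\item
If $X$ is generically flexible, then $\SAut(X)$ is infinitely transitive on $O$ \cite[Theorem~2.2]{AFKKZ}.
\item
If $X$ is a toric variety without torus factors, smooth in codimension two,
then finitely many $\Ga$-subgroups generate a group which is infinitely transitive on its open orbit \cite{AKZ}.
\item
On the affine space three $\Ga$-subgroups are enough \cite{AKZ}.
\end{enumerate}

They led to the problem considered here.

\medskip
\noindent{\bf Conjecture} (Arzhantsev, Kuyumzhiyan and Zaidenberg \cite{AKZ}).
{\it Every generically flexible affine variety has finitely many $\Ga$-subgroups
which generate a group acting infinitely transitively on its open orbit.}
\medskip

For a fixed $m$ a noetherian argument gives finitely many subgroups generating an $m$-transitive group.
The difficulty is to find one finite set which serves for all $m$.
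We prove the conjecture with the least possible number of subgroups:
{\it any $\Ga$-subgroup and one suitable conjugate of it will do}.
Moreover, $n+1$ conjugates generate a group which is infinitely transitive on the whole of $O$.

The approach is taken from the group classification of delay differential equations
by Dorodnitsyn, Kozlov, Meleshko and Winternitz \cite{DKMW}.
These authors prolong a Lie algebra of vector fields to two points $x$ and $x_-$
and collect the coefficients in a matrix $Z$.
The generic rank of $Z$ counts the ``strong'' invariants.
These are supplemented by ``weak'' invariants, which are invariant only on their own zero set.
Invariant equations are built from the two kinds.
We ask what happens when there are no two-point invariants of either kind.
The answer is that an infinite-dimensional algebra then has no invariants on any number of points.
This reduces the conjecture to finitely many rank conditions.

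The earlier work known to us treats particular varieties or particular vector fields.
Besides \cite{AKZ} we refer to \cite{LPS, AA} for the plane,
to \cite{Andrist19, BP} for the affine space,
to \cite{Andrist23} for $SL_2$ and a quadratic cone,
and to \cite{JC} for the classical groups.
Most of these papers compute the Lie algebra generated by explicit fields.
We never determine this algebra.
The facts on primitive Lie algebras that we use are classical \cite{GS, Guillemin, Draisma};
we include their proofs and do not need Cartan's classification.
The passage from pairs to $m$-tuples by commutators is modelled on a lemma of Ribet
on subgroups of products \cite{Ribet}.
A theorem of a similar shape, on algebraic independence of solutions of differential equations,
was proved by model-theoretic methods in \cite{FJM}.

Section~\ref{general_theory} introduces the prolongations.
The theorem on Lie algebras is proved in Section~\ref{algebras}
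and carried over to groups of automorphisms in Section~\ref{groups}.
The conjecture is proved in Section~\ref{two}.
Section~\ref{control} treats a control problem, and Section~\ref{Conclusion} collects the results.

\section{Lie algebras of vector fields prolonged to several points}
\label{general_theory}

In this section and the next $M$ is a connected real-analytic manifold, a connected complex manifold,
or a smooth irreducible variety over $\kk$, of dimension $n\geq1$.
Vector fields are analytic, holomorphic or regular, respectively,
and Lie algebras are taken over the corresponding ground field.
In all three cases a vector field is determined by its Taylor series at any one point.

Let $L$ be a Lie algebra of vector fields on $M$. We associate with it the following objects.

\begin{enumerate}
\item
Let $M^{(m)}$ be the space of $m$-tuples $y=(y_1,\dots,y_m)$ of distinct points.
The prolongation of $v\in L$ to $M^{(m)}$ is
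\begin{equation}
\mbox{\bf pr}\,v\,(y)=\bigl(v(y_1),\dots,v(y_m)\bigr)\in E_y=T_{y_1}M\oplus\dots\oplus T_{y_m}M .
\end{equation}
Prolongation preserves brackets.

\item
The vectors $\mbox{\bf pr}\,v\,(y)$, $v\in L$, are the rows of a matrix $Z_m(y)$ with $mn$ columns.
We call $L$ {\it $m$-transitive} if
\begin{equation}\label{rank}
\mbox{rank}\ Z_m(y)=mn\qquad\mbox{for every } y\in M^{(m)} .
\end{equation}
At generic points this condition excludes strong invariants.
At the remaining points it excludes weak ones.
Clearly (\ref{rank}) implies the same condition for smaller $m$.

\item
For $x\in M$ and $j\geq0$ let $L_x^j$ consist of the fields in $L$ of order at least $j$ at $x$,
that is, with no Taylor terms of degree less than $j$.
Thus $L^0_x=L$, and $L_x=L_x^1$ is the isotropy algebra.
These subspaces have finite codimension and zero intersection, and
\begin{equation}\label{filtration}
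[L_x^i,L_x^j]\subset L_x^{i+j-1},\qquad i+j\geq1 .
\end{equation}
\end{enumerate}

In the same way a Lie algebra $\aaa$ of formal vector fields at $x$ has a filtration $\aaa^j$.
A space of such fields is {\it transitive} if its values at $x$ span $T_xM$.
The algebra $\aaa$ is {\it primitive} if it is transitive and $\aaa^1$ is a maximal subalgebra.

One observation will be used repeatedly.
Let $a\neq0$ have order exactly $j\geq1$ at $x$.
The terms of degree $j-1$ in $[b,a]$ are the derivative of the leading part of $a$ in the direction $b(x)$.
Therefore
\begin{equation}\label{lowering}
\mbox{every transitive space contains a field $b$ such that $[b,a]$ has order exactly $j-1$.}
\end{equation}
In particular, if $\aaa$ is transitive, then $\aaa^1$ contains no nonzero ideal of $\aaa$.
Also, a field which vanishes at $x$ and commutes with a transitive space is zero.

\section{Lie algebras without two-point invariants}
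\label{algebras}

We begin with three lemmas.

\begin{lemma}\label{primitive}
A $2$-transitive algebra $L$ is primitive at every point $x\in M$.
\end{lemma}

\begin{proof}
Suppose that $S$ is a subalgebra strictly between $L_x$ and $L$.
The values of $S$ at $x$ form a nonzero proper subspace of $T_xM$.
Choose $s\in S$ with $s(x)\neq0$, and coordinates centred at $x$ in which $s=\partial/\partial z_1$.
In the algebraic case these coordinates are formal.

Consider the $n$-vector fields $w=v_1\wedge\dots\wedge v_n$ with $v_i\in S$.
All of them vanish at $x$.
The Lie derivative of $w$ along $s$ is a sum of fields of the same form.
Hence all derivatives of $w$ with respect to $z_1$ vanish at $x$, and $w$ vanishes on the $z_1$-axis.
So the fields $w$ have a common zero $y\neq x$.
In the algebraic case this follows from the Nullstellensatz:
if $x$ were an isolated common zero, their coefficients would generate an ideal of the local ring
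containing a power of the maximal ideal, and such an ideal does not vanish on the formal axis.

Thus the values of $S$ at $y$ do not span $T_yM$.
But by $2$-transitivity the values of $L_x\subset S$ do.
\end{proof}

\begin{lemma}\label{ideals}
Let $\aaa$ be a primitive Lie algebra of formal vector fields.
Every nonzero ideal of $\aaa$ is transitive.
If $[I,J]=0$ for some nonzero ideals $I$ and $J$, then $\aaa^2=0$.
\end{lemma}

\begin{proof}
A nonzero ideal $I$ is not contained in $\aaa^1$.
So the subalgebra $I+\aaa^1$ is all of $\aaa$, and $I$ is transitive.
If $I$ commutes with the transitive ideal $J$, then $I\cap\aaa^1=0$ by (\ref{lowering}).
Hence $[\aaa^2,I]\subset I\cap\aaa^1=0$, and (\ref{lowering}) gives $\aaa^2=0$.
\end{proof}

The next lemma says that vanishing to high order at one point does not force vanishing at another.

\begin{lemma}\label{pair}
Let $L$ be $2$-transitive, $x\neq y$ and $j\geq1$. If $L_y^j\subset L_x$, then $L_y^j=0$.
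\end{lemma}

\begin{proof}
By $2$-transitivity $L=L_x+L_y$.
By the Poincar\'e--Birkhoff--Witt theorem the enveloping algebra $\mathcal U(L)$
is then spanned by $\mathcal U(L_x)\,\mathcal U(L_y)$.
Let it act on $L$ by the adjoint representation.
By (\ref{filtration}) the space $L_y^j$ is stable under $L_y$.
The ideal of $L$ generated by $L_y^j$ is therefore
\[
\mathcal U(L)\cdot L_y^j=\mathcal U(L_x)\cdot L_y^j\subset L_x .
\]
An ideal contained in $L_x$ is zero.
\end{proof}

We can now prove the result on which the rest of the article depends.

\begin{theorem}\label{dichotomy}
Let $L$ be a $2$-transitive Lie algebra of vector fields on $M$.
\begin{enumerate}
\item If $\dim L<\infty$, then $L_x^3=0$ for all $x$, and so $\dim L\leq n\binom{n+2}{2}$.
\item If $\dim L=\infty$, then $L$ is $m$-transitive for every $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Suppose that $0\neq a\in L_x^3$.
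For any $b\in L$ the operator $\ad a\,\ad b$ maps each $L_x^j$ into $L_x^{j+1}$, so it is nilpotent.
Thus $a$ lies in the kernel of the Killing form.
Then $L$ is not semisimple and has a nonzero abelian ideal $I$.
Lemmas~\ref{primitive} and~\ref{ideals} with $J=I$ give $L_x^2=0$, a contradiction.
Hence $L$ embeds into the space of $2$-jets of vector fields at $x$.

2. Fix $x$. Let $\aaa$ be the Lie algebra of formal vector fields at $x$
which can be approximated to every order by elements of $L$.
It is primitive.
Indeed, $\aaa=L+\aaa^1$, so a subalgebra strictly between $\aaa^1$ and $\aaa$
would meet $L$ in a subalgebra strictly between $L_x$ and $L$.
Also $\aaa^2\neq0$, because $\dim L=\infty$.

For a finite set $F\subset M\setminus\{x\}$ let $I_F$ consist of the $a\in\aaa$
such that for every $j$ there is $v\in L$ with
\begin{equation}\label{IF}
a-v\in\aaa^j,\qquad v\in L_y^j\quad\mbox{for all } y\in F .
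\end{equation}
Suppose that (\ref{IF}) holds for $(a,v,F)$ and for $(a',v',F')$.
By (\ref{filtration}) it holds for $([a,a'],[v,v'],F\cup F')$ with $j-1$ in place of $j$. Therefore
\begin{equation}\label{product}
[I_F,I_{F'}]\subset I_{F\cup F'} .
\end{equation}
Since $I_\emptyset=\aaa$, every $I_F$ is an ideal of $\aaa$.

We claim that $I_{\{y\}}\neq0$ for every $y\neq x$.
Let $A_{i,j}$ be the image of $L_y^j$ in the finite-dimensional space $L/L_x^i$.
For fixed $i$ these subspaces decrease with $j$, so they equal some subspace $A_i$ for all large $j$.
The projection $A_{i+1}\to A_i$ is onto, as we see by taking $j$ large for both indices.
Each $L_y^j$ has finite codimension in $L$ and is therefore nonzero.
By Lemma~\ref{pair} we have $A_{1,j}\neq0$ for all $j$, so $A_1\neq0$.
Lift a nonzero element of $A_1$ successively to $A_2,A_3,\dots$\,.
The result is a nonzero element of $I_{\{y\}}$, which proves the claim.

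By Lemma~\ref{ideals} two nonzero ideals of $\aaa$ never commute.
Induction on the number of points of $F$, using (\ref{product}), shows that $I_F\neq0$ for all $F$.
By the same lemma $I_F$ is transitive.
Now (\ref{IF}) with $j=1$ gives a field in $L$ which vanishes on $F$ and has any prescribed value at $x$.
As $x$ and $F$ are arbitrary, (\ref{rank}) holds for all $m$.
\end{proof}

\begin{corollary}\label{criterion}
Each of the following conditions implies that $L$ is $m$-transitive for all $m$:
\begin{enumerate}
\item $L$ is $2$-transitive and contains a nonzero field of order at least three at some point;
\item $L$ is $m_0$-transitive, where $m_0=\binom{n+2}{2}+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both conditions exclude the first case of Theorem~\ref{dichotomy},
the second because it gives $\dim L\geq nm_0$.
\end{proof}

The projective algebra $\mathfrak{sl}_{n+1}$ on $\mathbb P^n$ is $2$-transitive and contains fields of order two.
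So the order three in Corollary~\ref{criterion} cannot be lowered.
Nor can the weak invariants be ignored.

\begin{example}
In the plane with coordinates $(x,y)$ take the algebra spanned by
\[
\partial_x,\qquad x\partial_x,\qquad x^2\partial_x,\qquad x^j\partial_y,\quad j\geq0 .
\]
It is infinite-dimensional and has no strong invariants on two or three points.
It has the weak two-point invariant $x_1-x_2$.
On four points the cross-ratio of $x_1,\dots,x_4$ is a strong invariant.
\end{example}

\section{Doubly transitive groups of automorphisms}
\label{groups}

Let $G$ be a group generated by connected algebraic groups acting on a variety $Y$ over $\kk$.
Let $L$ be the Lie algebra generated by the vector fields of these actions,
and $L(y)$ the space of its values at $y$.
By \cite[Propositions~1.3 and~1.5]{AFKKZ} every orbit $Gy$ is locally closed and is the image of a map
\begin{equation}\label{orbitmap}
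H_1\times\dots\times H_s\to Y,\qquad (h_1,\dots,h_s)\mapsto h_1\cdots h_s\,y ,
\end{equation}
where the $H_i$ are among the generating groups.
In particular, orbits are smooth and irreducible.
The following lemma is well known.

\begin{lemma}\label{orbits}
We have $T_y(Gy)=L(y)$.
Consequently, $G$ is $m$-transitive on an orbit of positive dimension
if and only if $L$ is $m$-transitive on it.
\end{lemma}

\begin{proof}
The fields of $L$ are tangent to the orbit, and we may assume that $Y=Gy$.
Let $H$ be one of the generating groups and $v\in L$.
The regular map $H\to T_yY/L(y)$, $h\mapsto(h_*v)(y)$, has zero Taylor series at the identity,
since its derivatives are values of iterated brackets.
So it vanishes. Hence the spaces $L(y)$ form a $G$-invariant distribution.
The differential of (\ref{orbitmap}) takes values in this distribution,
and in characteristic zero it is onto at some point.
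This proves the first statement.

Applied to the action on the irreducible variety $Y^{(m)}$, it shows that (\ref{rank}) holds
exactly when all orbits in $Y^{(m)}$ are open, that is, when there is only one.
\end{proof}

For the finite-dimensional case we quote two results.
By Kraft and Zaidenberg \cite{KZ}, if $X$ is affine, $G\subset\Aut(X)$ is generated by connected algebraic subgroups
and $\dim L<\infty$, then $G$ is an algebraic group.
By Knop \cite{Knop}, an effective $2$-transitive action of a connected linear algebraic group
is either the action of $PGL_{n+1}$ on $\mathbb P^n$ or an action on a vector space by affine transformations.

\begin{theorem}\label{groupdichotomy}
Let $X$ be an affine variety and let $G\subset\Aut(X)$ be generated by connected algebraic subgroups.
Suppose that $G$ is $2$-transitive on an orbit $Y$ of positive dimension.
Then either $G$ is infinitely transitive on $Y$,
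or $Y$ is a vector space on which $G$ acts through an algebraic group of affine transformations.
In particular, if $G$ is $3$-transitive on $Y$, it is infinitely transitive on $Y$.
\end{theorem}

\begin{proof}
Replace $X$ by the closure of $Y$ and $G$ by its image.
By Lemma~\ref{orbits} the algebra $L$ is $2$-transitive on $Y$.
If $\dim L=\infty$, we apply Theorem~\ref{dichotomy} and Lemma~\ref{orbits}.
Otherwise $G$ is algebraic, and Knop's theorem applies.
The case $Y=\mathbb P^n$ is impossible because $Y$ is quasi-affine.
Affine transformations preserve collinear triples and their ratios, so they do not act $3$-transitively.
\end{proof}

The next statement was proved by Arzhantsev and Zaidenberg \cite{AZ}
for groups generated by finitely many root subgroups on a toric affine variety.
Lemma~\ref{primitive} gives it in general.

\begin{theorem}\label{free}
Let $G$ and $Y$ be as in Theorem~\ref{groupdichotomy}, with $\dim Y\geq2$.
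Then $G$ contains a free group of rank two.
\end{theorem}

\begin{proof}
Suppose that it does not.
Then neither does the image of the stabilizer $G_x$ in $GL(T_xY)$, $x\in Y$.
By the Tits alternative in characteristic zero \cite{Tits72} this image is virtually solvable.
By the Lie--Kolchin theorem some line $\ell\subset T_xY$ has a finite $G_x$-orbit.
The $G$-orbit of $\ell$ in the projectivized tangent bundle of $Y$ then has the same dimension as $Y$.
By Lemma~\ref{orbits} its tangent space at $\ell$ projects onto $T_xY$, and hence isomorphically.
So the lift of any $v\in L_x$ vanishes at $\ell$, which means that the linear part of $v$ preserves $\ell$.
Then $\{v\in L: v(x)\in\ell\}$ is a subalgebra strictly between $L_x$ and $L$.
This contradicts Lemma~\ref{primitive}.
\end{proof}

\begin{example}
We recover a known case \cite{LPS} by a two-point computation.
Let $G$ be generated by the flows of $y\partial_x$ and $x^2\partial_y$ on $\kk^2\setminus\{0\}$.
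Up to factors these fields have the Hamiltonians $y^2$ and $x^3$.
Their Poisson brackets give all cubic forms, and then all quartic forms.
At two linearly independent points the gradients of a cubic form can be chosen independently.
At two points $p$ and $\lambda p$, $\lambda\neq0,1$, cubics and quartics give all pairs
$(w,\lambda^2w)$ and $(w,\lambda^3w)$.
So $L$ is $2$-transitive.
It contains $x^3\partial_y$, which has order three at $(0,1)$.
By Corollary~\ref{criterion} the group is infinitely transitive.
\end{example}

\section{Infinitely transitive groups generated by two unipotent subgroups}
\label{two}

Let $X$ be generically flexible of dimension $n\geq2$, and let $O$ be the open orbit of $\Gamma=\SAut(X)$.
We fix a nonzero LND $\delta$, with flow $U$ and zero set $\Sigma\subset O$.
We shall show that $\delta$ and a sufficiently general conjugate $g_*\delta$
satisfy the second condition of Corollary~\ref{criterion} on an open set.
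The argument combines the use of replicas and of Kleiman-type transversality in \cite{AFKKZ}
with the jet count that shows generic vector fields to be bracket generating \cite{Lobry, AS}.

A {\it family} in $\Gamma$ is a map
\begin{equation}\label{family}
t\mapsto g_t=\exp(t_1\partial_1)\cdots\exp(t_N\partial_N),\qquad t\in\kk^N ,
\end{equation}
where the $\partial_a$ are LNDs.
Products and inverses of families are families.
We call a subset of $\Gamma$ {\it open} if its preimage under every family is open.
Any finite subset of $\Gamma$ lies in a single family.
Hence finitely many nonempty open subsets of $\Gamma$ have a common point.

The {\it velocities} of (\ref{family}) are the vector fields $v_a(t)=(\partial g_t/\partial t_a)\circ g_t^{-1}$.
Each $v_a(t)$ is a conjugate of $\partial_a$, and $v_a(0)=\partial_a$.
For any vector field $w$ we have
\begin{equation}\label{velocity}
\frac{\partial}{\partial t_a}\,(g_t)_*w=-[v_a(t),(g_t)_*w] .
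\end{equation}

Let $\LL$ be the linear span of all LNDs.
For an LND $\partial$ the field $\exp(t\partial)_*w$ is a polynomial in $t$.
By (\ref{velocity}) a $\Gamma$-stable space of vector fields is therefore stable under $\ad\LL$.
In particular, $\LL$ is a Lie algebra.
It is $2$-transitive on $O$, by result~1 of the Introduction and Lemma~\ref{orbits}.

\begin{lemma}\label{span}
Let $x\in O$ and let $W$ be a proper subspace of $T_xO$.
The set of $g\in\Gamma$ with $(g_*\delta)(x)\notin W$ is open and nonempty.
\end{lemma}

\begin{proof}
Openness is clear. The conjugates of $\delta$ span a nonzero ideal of $\LL$.
It is transitive at $x$ by Lemmas~\ref{primitive} and~\ref{ideals}.
\end{proof}

Fix $m\geq1$ and put $p=2mn-1$. For $y\in O^{(m)}$ and a vector field $w$ let
\begin{equation}
\Phi_y(w)=\Bigl(\bigl((\ad\delta)^jw\bigr)(y_i)\Bigr)_{0\leq j\leq p,\ 1\leq i\leq m}\in E_y^{\,p+1} .
\end{equation}
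We regard $\Phi_y(w)$ as a matrix with $p+1$ rows and $mn$ columns.
It consists of rows of the matrix $Z_m(y)$ of the algebra generated by $\delta$ and $w$.

\begin{lemma}\label{onto}
Let $\eta$ be a vector field. If $\delta$ and $\eta$ are nonzero at all the points $y_i$, then the linear map
$\LL\to E_y^{\,p+1}$, $v\mapsto\Phi_y([v,\eta])$, is onto.
\end{lemma}

\begin{proof}
Fix $j\leq p$ and a hyperplane $W\subset T_{y_1}O$. We shall find $v\in\LL$ such that
\begin{equation}\label{triangular}
\bigl((\ad\delta)^l[v,\eta]\bigr)(y_i)\quad
\begin{cases}
=0 & \mbox{if } i\geq2,\ l\leq p,\\
=0 & \mbox{if } i=1,\ l<j,\\
\notin W & \mbox{if } i=1,\ l=j.
\end{cases}
\end{equation}
The same construction applies at each of the other points.
Since $W$ is arbitrary, the lemma then follows by descending induction on $j$.

The kernel of $\delta$ in $\kk[X]$ has transcendence degree $n-1\geq1$.
Choose algebraically independent $f_1,\dots,f_{n-1}$ in it.
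On a dense open set $O_1\subset O$ the field $\delta$ is nonzero
and spans the common kernel of $df_1,\dots,df_{n-1}$.
Consider the following conditions on $g\in\Gamma$:
\begin{enumerate}
\item $g^{-1}y_1\in O_1$;
\item $f_1(g^{-1}y_1)\neq f_1(g^{-1}y_i)$ for $i\geq2$;
\item $(g_*\delta)(y_1)$ lies in none of the subspaces $W$, $\kk\,\delta(y_1)$, $\kk\,\eta(y_1)$.
\end{enumerate}
They are open. The first two can be satisfied because $\Gamma$ is $m$-transitive on $O$,
and the third by Lemma~\ref{span}, as $n\geq 2$.
Choose $g$ satisfying all three and put $\partial=g_*\delta$.
The functions $f_a\circ g^{-1}$ lie in $\ker\partial$.
By conditions 1 and 3, a suitable linear combination of these functions and a constant
gives $f\in\ker\partial$ with
\[
f(y_1)=0,\qquad (\delta f)(y_1)\neq0,\qquad (\eta f)(y_1)\neq0 .
\]
By condition 2, some polynomial $h$ in $f_1\circ g^{-1}$ equals $1$ at $y_1$ and $0$ at the other $y_i$.

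The field $v=f^{j+1}h^{p+2}\partial$ is an LND, because its coefficient lies in $\ker\partial$.
It has order at least $p+2$ at $y_2,\dots,y_m$, which gives the first line of (\ref{triangular}).
Further,
\[
[v,\eta]=-(j+1)f^j(\eta f)\,h^{p+2}\partial+f^{j+1}w
\]
for some vector field $w$. This gives the second line, and also
\[
\bigl((\ad\delta)^j[v,\eta]\bigr)(y_1)=-(j+1)!\,\bigl((\eta f)(\delta f)^j\bigr)(y_1)\;\partial(y_1)\notin W .
\]
\end{proof}

\begin{lemma}\label{generic}
Every nonempty open set $\Omega\subset\Gamma$ contains an element $g$ such that
the Lie algebra generated by $\delta$ and $g_*\delta$ is $m$-transitive on $O\setminus(\Sigma\cup g\Sigma)$.
\end{lemma}

\begin{proof}
For $y\in O^{(m)}$ let $J_y$ be the image of $\LL$ in the space of $(p+1)$-jets of vector fields at $y_1,\dots,y_m$.
Its dimension does not depend on $y$, since $\Gamma$ is transitive on $O^{(m)}$ and preserves $\LL$.
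The set of $y$ at which the jets of given LNDs span $J_y$ is therefore open.
By quasi-compactness there are LNDs $\partial_1,\dots,\partial_N$ whose jets span $J_y$ for all $y$.
Let $h_s$, $s\in\kk^N$, be the corresponding family.
For each $y$, the parameters $s$ at which its velocities fail to span $J_y$ form a closed set $C(y)$.
This set is proper, since it does not contain $0$.

Let $h'_r$ be a family which meets $\Omega$. Put $q=mn+1$ and
\[
g_t=h_{s_1}\cdots h_{s_q}h'_r,\qquad t=(s_1,\dots,s_q,r)\in T ,
\]
where $T$ is the affine space of all the parameters.
The velocities of $g_t$ with respect to $s_i$ are the images of those of $h_{s_i}$ under $h_{s_1}\cdots h_{s_{i-1}}$.
So if the velocities of $g_t$ do not span $J_y$, then
\[
s_i\in C\bigl((h_{s_1}\cdots h_{s_{i-1}})^{-1}y\bigr),\qquad i=1,\dots,q .
\]
Once $s_1,\dots,s_{i-1}$ are fixed, the $i$-th condition confines $s_i$ to a proper closed set.
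Hence for fixed $y$ such $t$ form a set of codimension at least $mn+1$ in $T$.

Now fix $y$ with all $y_i\notin\Sigma$.
On the open set of those $t$ for which all $y_i\notin g_t\Sigma$ consider the map
\begin{equation}\label{Psi}
t\mapsto\Phi_y\bigl((g_t)_*\delta\bigr)\in E_y^{\,p+1} .
\end{equation}
The expression $\Phi_y([v,\eta])$ depends only on the $(p+1)$-jets of $v$ at the points $y_i$.
By (\ref{velocity}) and Lemma~\ref{onto}, the map (\ref{Psi}) is therefore smooth
at every $t$ where the velocities span $J_y$.
The matrices of rank less than $mn$ have codimension $(p+1)-mn+1=mn+1$ in $E_y^{\,p+1}$.
It follows that the set $B_y$ of parameters $t$ at which (\ref{Psi}) is defined
and has as its value a matrix of rank less than $mn$ is of codimension at least $mn+1$ in $T$.

The pairs $(t,y)$ with $t\in B_y$ form a locally closed subset of $T\times O^{(m)}$.
Since $\dim O^{(m)}=mn$, its dimension is less than $\dim T$.
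So its projection to $T$ is not dense, and we can choose $t$ outside this projection with $g_t\in\Omega$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a generically flexible affine variety of dimension $n\geq2$,
let $O$ be the open orbit of $\SAut(X)$, and let $U$ be any $\Ga$-subgroup of $\Aut(X)$.
\begin{enumerate}
\item
There is $g\in\SAut(X)$ such that the group $G=\langle U,\,gUg^{-1}\rangle$
has an open orbit $O_G$ and is infinitely transitive on it.
The set $O\setminus O_G$ has dimension at most $n-2$, and it is empty if $U$ has no fixed points in $O$.
\item
There are $n+1$ conjugates of $U$ which generate a group acting infinitely transitively on $O$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. On each $(n-1)$-dimensional component $D$ of $\Sigma$ choose a smooth point.
Let $\Omega$ be the set of $g$ for which neither $g_*\delta$ nor $(g^{-1})_*\delta$
is tangent to $D$ at this point, for any $D$.
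By Lemma~\ref{span} it is open and nonempty.
Take $g\in\Omega$ as in Lemma~\ref{generic}, with $m=\binom{n+2}{2}+1$.
Put $O'=O\setminus(\Sigma\cup g\Sigma)$.
By Corollary~\ref{criterion}, applied to $M=O'$,
the algebra $L$ generated by $\delta$ and $g_*\delta$ is $m$-transitive on $O'$ for {\it every} $m$.

By Lemma~\ref{orbits} each point of $O'$ has an open $G$-orbit.
So there is an open orbit $O_G$, and it contains $O'$.
Let $Q$ be any $G$-orbit in $O_G^{(m)}$.
For each $i$ the tuples in $Q$ whose $i$-th point lies in $O'$ form a nonempty open subset of $Q$.
Since $Q$ is irreducible, it meets $(O')^{(m)}$, and so it is open by Lemma~\ref{orbits}.
Thus $O_G^{(m)}$ is a single orbit for every $m$.

The closed set $O\setminus O_G$ lies in $\Sigma\cup g\Sigma$, so it is empty if $\Sigma$ is.
Its irreducible components are $G$-invariant.
A component of dimension $n-1$ would be some $D$ or $gD$, with both $\delta$ and $g_*\delta$ tangent to it.
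This is excluded by the choice of $\Omega$.

2. Put $G_2=G$. Suppose that $G_r\supset G$ is generated by $r$ conjugates of $U$,
and let $C_r\neq\emptyset$ be the complement in $O$ of its open orbit.
By Lemma~\ref{span} some conjugate of $\delta$ is tangent to none of the components of $C_r$.
Adding its flow we obtain a group $G_{r+1}$.
The components of $C_{r+1}\subset C_r$ are invariant under this flow,
so none of them is a component of $C_r$, and $\dim C_{r+1}<\dim C_r$.
Since $\dim C_2\leq n-2$, we reach a group transitive on $O$ with at most $n+1$ conjugates.
The argument with the orbit $Q$ in part~1 applies to this group and shows that it is infinitely transitive on $O$.
\end{proof}

Part~1 proves the conjecture.
The number two is optimal, since a single $\Ga$-subgroup has orbits of dimension at most one.
Two subgroups are enough for the whole variety in the following cases, among others:
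the affine space $\kk^n$, $n\geq 2$, where $U$ is a group of translations,
and any connected semisimple group, where $U$ is a root subgroup acting by left multiplication.

\section{Simultaneous control of many particles}
\label{control}

Let $X_1,\dots,X_r$ be complete analytic vector fields on a connected real-analytic manifold $M$
of dimension $n\geq2$, and let $L$ be the Lie algebra which they generate.
Suppose that $m$ particles obey the same equation with the same control,
\begin{equation}\label{system}
\dot y_i=\sum_{a=1}^r u_a(t)X_a(y_i),\qquad i=1,\dots,m .
\end{equation}
We use piecewise constant real controls with one nonzero component at a time.
The system is {\it $m$-controllable} if any $m$ distinct points can be steered to any other $m$ distinct points.
This property is studied in ensemble control
and, under the name of universal interpolation, in the theory of neural ODEs.
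It is known to hold for all $m$ for generic vector fields and for various explicit ones \cite{AS, CLT}.
Theorem~\ref{dichotomy} gives a test for an arbitrary given system.

\begin{theorem}\label{controltheorem}
The system~(\ref{system}) is $m$-controllable for all $m$ if and only if
it is $2$-controllable and $\dim L=\infty$.
This is the case whenever it is $4$-controllable.
\end{theorem}

\begin{proof}
By the orbit theorem for analytic vector fields \cite{Nagano, Sussmann},
the set reachable from $y\in M^{(m)}$ is an immersed submanifold whose tangent space is spanned by the rows of $Z_m(y)$.
As $M^{(m)}$ is connected, $m$-controllability is equivalent to (\ref{rank}).
The first statement now follows from Theorem~\ref{dichotomy}.

If $\dim L<\infty$, then by Palais' theorem \cite{Palais} the flows of the $X_a$
generate a connected Lie group of transformations of $M$.
By Tits' classification \cite{Tits55, Kramer} no such group is $4$-transitive on a manifold of positive dimension.
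\end{proof}

\begin{example}
Let the $X_a$ be a basis of the M\"obius algebra $\mathfrak{so}(n+1,1)$ on the sphere $S^n$.
Any three points can be steered, but four points on a circle always remain on a circle.
So the number four in Theorem~\ref{controltheorem} cannot be lowered.
\end{example}

\begin{example}
In $\mathbb R^2$ take
\[
X_1=\partial_x,\qquad X_2=\partial_y,\qquad X_3=\sigma(x)\partial_y,\qquad X_4=\sigma(y)\partial_x,
\qquad \sigma=\tanh .
\]
Since $L$ contains the translations, it is $2$-transitive if the differences of its values
at two distinct points $(x,y)$ and $(x_-,y_-)$ span $\mathbb R^2$.
By symmetry we may assume that $x\neq x_-$. Then $X_3$ gives the vertical direction.
A difference with nonzero horizontal component is given by $X_4$ if $y\neq y_-$,
and by $[X_3,X_4]$ if $y=y_-$.
The fields $\sigma^{(j)}(x)\partial_y\in L$ are linearly independent,
because $\sigma^{(j)}$ is a polynomial of degree $j+1$ in $\sigma$.
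Hence any finite number of particles can be steered.
\end{example}

\section{Conclusion}
\label{Conclusion}

The results obtained above are the following.

\begin{enumerate}
\item
A Lie algebra of analytic or algebraic vector fields with no strong and no weak two-point invariants
either is finite-dimensional, with its elements determined by their $2$-jets,
or has no invariants on any number of points (Theorem~\ref{dichotomy}).

\item
For groups of automorphisms of affine varieties generated by connected algebraic subgroups,
$3$-transitivity on an orbit implies infinite transitivity.
Already $2$-transitivity implies it, except for groups of affine transformations (Theorem~\ref{groupdichotomy}).
On an orbit of dimension at least two, a $2$-transitive group of this kind
contains a free group of rank two (Theorem~\ref{free}).

\item
The conjecture of Arzhantsev, Kuyumzhiyan and Zaidenberg is true, with two conjugate $\Ga$-subgroups.
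The whole open orbit of $\SAut(X)$ is reached with $n+1$ conjugates (Theorem~\ref{main}).

\item
For the control systems~(\ref{system}) the case of four particles decides the case of arbitrarily many
(Theorem~\ref{controltheorem}).
\end{enumerate}

It is instructive to compare the first item with the situation in \cite{DKMW}.
There the algebra must have two-point invariants, since the delay equation is built from them,
and infinite-dimensional algebras occur for linear and linearizable equations.
Here there are no such invariants, and infinite dimension leads to infinite transitivity.

We do not know whether the number $n+1$ in Theorem~\ref{main} can be replaced by a constant
when all $\Ga$-subgroups have fixed points in $O$.
The proofs use analyticity and characteristic zero,
and we make no claim for smooth vector fields or for positive characteristic.

\end{document}
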